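\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Propo}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\rs}{\mathbb R}
\newcommand{\zs}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The ISE and the integrated Brownian bridge]{The ISE is a time-changed integrated Brownian bridge.\\ Applications to limit laws for embedded trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vertical profile of a large embedded tree converges to the density $f$ of the integrated superBrownian excursion (ISE). Bousquet-M\'elou computed the law of $f$ at one point. We determine the law of the whole function. Subtract its mean from a Brownian bridge, integrate, and cut the resulting periodic function at its minimum. If $Y$ is the excursion thus obtained, then $f$, read at its quantile of order $u$, is the process $2\sqrt{Y(u)}$. This follows from an exact identity for finite trees, in which a Jacobian is evaluated by the matrix-tree theorem. It extends to inhomogeneous continuum random trees.

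We then prove the conjecture of Chapuy and Marckert that $f$ solves a second-order stochastic differential equation, and give the drift in closed form. Finally, we show that this process is the limit of the vertical profile of size-conditioned branching random walks under second moment assumptions only, with arbitrary dependence between siblings.
\end{abstract}
\maketitle

\section{Introduction}
Take a random tree with $n$ nodes, label its root $0$, and let the labels perform a centred walk along the branches. The numbers $X_n(j)$ of nodes with label $j$ form the \emph{vertical profile} of the tree. For three families of trees and for each fixed $\lambda$, Bousquet-M\'elou~\cite{BM} found the limit law of $n^{-3/4}X_n(\lfloor\lambda n^{1/4}\rfloor)$, in the form of a contour integral for its Laplace transform near the origin. Up to scaling, the limit is the value at $\lambda$ of the random density $f$ of the ISE~\cite{BMJ}. We answer three questions raised by this local limit law.

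\begin{enumerate}
\item \emph{What is the law of the whole function $f$?} Let $B$ be a standard Brownian bridge, and let $Z$ be the $1$-periodic function defined by
\begin{equation}\label{defZ}
Z'=B-\int_0^1B\quad\text{on }[0,1],\qquad \int_0^1Z=0 .
\end{equation}
It attains its minimum at a single point $s_*$ modulo $1$. Put
\begin{equation}\label{defY}
Y(u)=Z(s_*+u)-Z(s_*),\qquad 0\le u\le1 .
\end{equation}
We prove (Theorem~\ref{thm-law}) that if $F$ is the distribution function of the ISE, then
$$
\big(f(F^{-1}(u))\big)_{0<u<1}\ \stackrel{d}{=}\ \big(2\sqrt{Y(u)}\big)_{0<u<1},
$$
and that $F(0)$ is uniform and independent of this process. These two facts determine the law of $f$.

\item \emph{Is $f$ a diffusion?} Chapuy and Marckert~\cite[Conjecture~7]{CM} conjectured that $f$, seen from the left end of its support, satisfies a stochastic differential equation for $f'$ whose drift depends on $f'$, $f$ and $F$. We prove this and express the drift with the Airy function (Theorem~\ref{thm-sde}).

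\item \emph{For which trees does the local limit law hold?} We prove it, for the whole profile and its discrete derivative, for size-conditioned branching random walks whose offspring and displacements have finite variance. The displacements of siblings may depend on each other and on their number (Theorem~\ref{thm-univ}).
\end{enumerate}

\subsection{Embedded trees and the ISE}
The ISE was introduced by Aldous~\cite{Al}. It is the occupation measure of Brownian motion indexed by the continuum random tree, and has compact support. We use the normalization of~\cite{Al,BMJ}, in which the tree is coded by twice the standard Brownian excursion $\mathbf e$. The measure considered in~\cite{BM} is its image under $x\mapsto2^{1/4}x$.

Bousquet-M\'elou and Janson~\cite{BMJ} proved that $f$ exists and is the uniform limit of the profile for the families of~\cite{BM}. Devroye and Janson~\cite{DJ} extended the convergence to Galton--Watson trees with i.i.d.\ displacements. Chapuy and Marckert~\cite{CM} proved that $f$ is $C^1$, with convergence of the derivative for binary trees. They were led to the triple $(f',f,F)$, and to their conjecture, by the product formulas of~\cite{BMC}. Markov properties of discrete profiles are studied further in~\cite{MD,DMD}.

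More is known when the total mass is not fixed. Le Gall~\cite{LG} proved that the density and its derivative then form a Markov process, and Le Gall and Perkins~\cite{LGP} found its stochastic differential equation. They point out that their result could probably be used to treat the ISE, but leave this open. A related equation holds in the Brownian plane~\cite{LGplane}, and several explicit laws at the point $0$ are given in~\cite{LGR}. Our proofs do not use these results, and to our knowledge the representation by~\eqref{defZ}--\eqref{defY} is new in either setting.

This representation is the vertical counterpart of Jeulin's identity~\cite{Je}, according to which the local time of $\mathbf e$, read at its quantiles, is distributed as $2\mathbf e$. That identity describes the \emph{horizontal} profile of trees. Aldous, Miermont and Pitman~\cite{AMP} extended it by means of $p$-trees and of points thrown uniformly on a circle, and we use the same two objects in a different way. Cutting at the minimum goes back to Vervaat~\cite{Ve}.

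\subsection{Overview of the paper}
Section~\ref{sec-exact} contains the exact result on which the representation rests. Section~\ref{sec-law} passes to the limit. In Section~\ref{sec-sde} we compute the transitions of $(Y,Y')$ and derive the differential equation. Section~\ref{sec-univ} deals with general trees.

We write $\TT=\rs/\zs$ and identify functions on $\TT$ with $1$-periodic functions. We let
$$
\Lambda(s)=\tfrac12\big(s-\tfrac12\big)^2-\tfrac1{24}=2\sum_{k\ge1}\frac{\cos2\pi ks}{(2\pi k)^2},\qquad 0\le s\le 1,
$$
so that $\Lambda''=1-\delta_0$ on $\TT$. Since $Z''$ is a white noise minus its mean,
\begin{equation}\label{fourier}
Z(s)=\sqrt2\sum_{k\ge1}\frac{N_k\cos2\pi ks+N_k'\sin2\pi ks}{(2\pi k)^2}
\end{equation}
with independent standard Gaussian variables $N_k,N'_k$. Thus $Z$ is stationary, with covariance $\int_\TT\Lambda(s-a)\Lambda(t-a)\,da$. The letters $c,C$ denote positive constants.

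\section{An exact result}\label{sec-exact}
Let $n\ge2$ and let $p_1,\dots,p_n$ be positive numbers with sum $1$. The \emph{$p$-tree} is the random rooted tree on $\{1,\dots,n\}$ which equals a given tree, with root $r$ and parent map $v\mapsto v^-$, with probability $\prod_{v\ne r}p_{v^-}$. These probabilities add up to $1$ by Cayley's multinomial formula (see~\cite{CP}). For $p_v=1/n$ this is the uniform rooted Cayley tree.

Let $R$ be the root. Give the edges i.i.d.\ increments with density $m(x)=e^{-|x|}/2$, and let $x_v$ be the resulting label of $v$, with $x_R=0$. The \emph{smoothed profile} and its distribution function are
$$
g(x)=\sum_vp_v\,m(x-x_v),\qquad G(x)=\int_{-\infty}^xg .
$$
For $a\in\TT^n$, put $Z_a(s)=\sum_vp_v\Lambda(s-a_v)$.

\begin{Theorem}[{\bf The smoothed profile of a $p$-tree}]\label{thm-exact}
Let $\Theta$ be uniform on $\TT$ and independent of the labelled tree. Then the points
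$$
A_v=\Theta+G(x_v)\bmod1,\qquad1\le v\le n,
$$
are independent and uniform on $\TT$. They are independent of $R$, which has law $p$. Moreover, $\Theta$ is the only minimum point of $Z_A$, and for $0<u<1$,
\begin{equation}\label{exact}
\tfrac12\,g\big(G^{-1}(u)\big)^2=Z_A(\Theta+u)-Z_A(\Theta).
\end{equation}
\end{Theorem}

\begin{proof}
\emph{A deterministic identity.} Define $g$ and $G$ as above for an arbitrary $x\in\rs^n$, and let $u_v=G(x_v)\in(0,1)$. The $u_v$ do not change if all labels are translated. Since $m''=m-\delta_0$, we have $g'(y)=G(y)-\sum_vp_v\one_{x_v\le y}$ away from the points $x_v$. Hence the positive function $Y_x(u)=g(G^{-1}(u))^2/2$ satisfies
$$
Y_x'(u)=g'(G^{-1}(u))=u-\sum_vp_v\one_{u_v\le u}
$$
away from the points $u_v$. Both $Y_x$ and $Y_x'$ tend to $0$ at the two ends of $(0,1)$. As a function on $\TT$, therefore, $Y_x$ has second derivative $1-\sum_vp_v\delta_{u_v}$. It thus differs from $Z_{(u_1,\dots,u_n)}$ by a constant, and its only minimum point is $0$. This proves the last sentence of the theorem. We also have
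\begin{equation}\label{recover}
x_v-x_w=\int_{u_w}^{u_v}\frac{du}{\sqrt{2Y_x(u)}} .
\end{equation}

\emph{An injective map.} Consider the $C^1$ map
$$
\Phi:\rs^{n-1}\to\TT^{n-1},\qquad(x_v-x_n)_{v<n}\longmapsto(u_v-u_n\bmod1)_{v<n}.
$$
The value of $\Phi$ gives $(u_1,\dots,u_n)$ up to a rotation. The rotation is fixed by the condition that $Z_{(u_1,\dots,u_n)}$ has its only minimum at $0$. We thus recover the $u_v$, then $Y_x$, then the differences~\eqref{recover}. So $\Phi$ is injective.

\emph{Its Jacobian.} The matrix $L=(\partial u_v/\partial x_w)_{1\le v,w\le n}$ has entries
$$
L_{vw}=-p_w\,m(x_v-x_w)\quad(w\ne v),\qquad L_{vv}=\sum_{w\ne v}p_w\,m(x_v-x_w).
$$
It kills the constant vectors, and the differential of $\Phi$ is the map it induces on the quotient of $\rs^n$ by these vectors. The Jacobian $J$ of $\Phi$ is therefore the sum of the principal minors of $L$ of order $n-1$. By the matrix-tree theorem for weighted directed graphs~\cite{Ch}, the minor obtained by deleting row and column $r$ is
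$$
J_r(x)=\sum_{\text{trees with root }r}\ \prod_{v\ne r}p_{v^-}\,m(x_v-x_{v^-}).
$$
This is exactly the joint density of the event $R=r$ and of the vector $(x_v-x_n)_{v<n}$. Since $m$ is even and $\prod_{v\ne r}p_{v^-}=p_r\prod_vp_v^{\deg(v)-1}$, we have $J_r=p_rJ$. Hence $R$ has law $p$ and is independent of the label differences, whose density is $J>0$.

By the change of variables formula, $\Phi$ sends the law of the label differences to the Lebesgue measure restricted to the image of $\Phi$. This measure has mass $1$, and so does $\TT^{n-1}$. It is therefore the uniform law on $\TT^{n-1}$. Adding the independent rotation $\Theta$ gives the uniform law on $\TT^n$.
\end{proof}

\noindent{\bf Remark.} For $p_v=1/n$, the numbers $nG(x_v)-1/2$ are the mean scores of a tournament between players of strengths $x_v$. Maps from strengths to mean scores are classical in the theory of paired comparisons; see for instance~\cite{AK}.

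\section{The density of the ISE}\label{sec-law}
We begin with some consequences of our main theorem which can be stated without reference to $Y$.

\begin{Propo}[{\bf Functionals of the density}]\label{prop-funct}
The following hold.
\begin{enumerate}
\item[(i)] The variable $f'(0)$ is centred Gaussian with variance $1/3$.
\item[(ii)] The pair $(-\min f',\ \max f'-\min f')$ has the law of $\big(2\int_0^1\mathbf e,\ 2\max\mathbf e\big)$.
\item[(iii)] For $\lambda>0$, $\ \EE\exp\big(-\lambda\int_\rs f f'^2\big)=\sqrt{2\lambda}/\sinh\sqrt{2\lambda}$.
\item[(iv)] As $x\to\infty$, $\ \PP(\max f>x)=\exp\big(-(6+o(1))x^4\big)$.
\end{enumerate}
\end{Propo}

\begin{Theorem}[{\bf The law of the ISE}]\label{thm-law}
Let $Y$ be given by~\eqref{defZ}--\eqref{defY}, let $U$ be uniform on $(0,1)$ and independent of $Y$, and put
\begin{equation}\label{defQ}
Q(u)=\int_U^u\frac{ds}{2\sqrt{Y(s)}},\qquad0<u<1 .
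\end{equation}
Then the image under $Q$ of the Lebesgue measure on $(0,1)$ is distributed as the ISE. Its density $f$ is $C^1$ on $\rs$, vanishes outside the interval $(Q(0+),Q(1-))$, and satisfies
\begin{equation}\label{fY}
f(Q(u))=2\sqrt{Y(u)},\qquad f'(Q(u))=2Y'(u).
\end{equation}
\end{Theorem}

From now on the ISE is realized in this way, so that $Q=F^{-1}$ and $U=F(0)$. The proof applies to a wider class of trees. For each $n$, let $p_1\ge\dots\ge p_n$ be weights as in Section~\ref{sec-exact}, and let $\sigma_n=(\sum_vp_v^2)^{1/2}$. Assume that, as $n\to\infty$,
\begin{equation}\label{regime}
p_1\to0,\qquad p_i/\sigma_n\to\theta_i\quad(i\ge1).
\end{equation}
Put $\theta_0=(1-\sum_{i\ge1}\theta_i^2)^{1/2}$ and
$$
Z_\theta=\theta_0Z+\sum_{i\ge1}\theta_i\,\Lambda(\cdot-A_i),
$$
where the $A_i$ are uniform on $\TT$ and independent of each other and of $Z$. The series converges in mean square in the Sobolev space $H^1(\TT)$, so $Z_\theta$ is continuous.

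\begin{Theorem}[{\bf Inhomogeneous trees}]\label{thm-p}
Almost surely $Z_\theta$ has a single minimum point. Define $Y$ and $Q$ by~\eqref{defY} and~\eqref{defQ}, with $Z_\theta$ in place of $Z$. Under~\eqref{regime}, the random measure
$$
\mu_n=\sum_vp_v\,\delta_{x_v\sqrt{\sigma_n/2}}
$$
converges in distribution to the image $\mu_\theta$ of the Lebesgue measure under $Q$. This measure has a continuous density, equal to $2\sqrt{Y(u)}$ at the point $Q(u)$ and to $0$ outside the range of $Q$.
\end{Theorem}

\noindent{\bf Comments}\\
{\bf 1.} The width of the support of the ISE is $\int_0^1du/(2\sqrt{Y(u)})$. Up to a constant factor, this is also the limit law of the rescaled radius of random quadrangulations~\cite{CS}.\\
{\bf 2.} Assume $\theta_0>0$ or $\sum\theta_i=\infty$. By~\cite{CP}, the subtree spanned by the root and $k$ nodes sampled from $p$, with distances multiplied by $\sigma_n$, converges to the corresponding marginal of the inhomogeneous continuum random tree with parameter $\theta$. Apply the central limit theorem on each branch, recalling that $m$ has variance $2$. It follows that $\mu_\theta$ is the occupation measure of Brownian motion indexed by that tree.

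\subsection{Proof of Theorem~\ref{thm-p}}
\emph{The minimum is unique.} We differentiate the minimum with respect to a parameter, a familiar device for Gaussian processes. Suppose first that $\theta_0>0$. By~\eqref{fourier}, $Z_\theta(s)=H(s)+\alpha\cos2\pi s+\alpha'\sin2\pi s$, where $(\alpha,\alpha')$ has a density and is independent of $H$. For fixed $H$, the minimum is a concave function of $(\alpha,\alpha')$, hence is differentiable almost everywhere. At a point of differentiability its gradient equals $(\cos2\pi s,\sin2\pi s)$ for every minimum point $s$. So there is only one.

If $\theta_0=0$, then $\theta_1>0$ and $Z_\theta=H+\theta_1\Lambda(\cdot-A_1)$ with $H$ independent of $A_1$. The function $\psi(a)=\min_s\big(H(s)+\theta_1\Lambda(s-a)\big)$ is Lipschitz. Let $a$ be a point where it is differentiable, and let $s$ be a corresponding minimum point. Then $a'\mapsto\theta_1\Lambda(s-a')-\psi(a')$ is minimal at $a'=a$. As $\Lambda$ has a concave corner at $0$, this forces $s\ne a$, and then $\psi'(a)=-\theta_1\Lambda'(s-a)$. Since $\Lambda'$ is injective on $\TT\setminus\{0\}$, the point $s$ is unique.

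\smallskip
\emph{Convergence on the circle.} In the notation of Theorem~\ref{thm-exact}, let $Z_n=Z_A/\sigma_n$. We have $\int_\TT Z_n=0$ and $\EE\int_\TT(Z_n')^2=1/12$, so the sequence $Z_n$ is tight in $C(\TT)$. Let $I_n\to\infty$ slowly enough that $\sum_{i\le I_n}(p_i/\sigma_n-\theta_i)^2\to0$. The first $I_n$ terms of $Z_n$ converge in law to $\sum_i\theta_i\Lambda(\cdot-A_i)$. The other terms are independent of them. Their coefficients tend uniformly to $0$, and the sum of the squares of these coefficients tends to $\theta_0^2$. By Lindeberg's theorem, the finite-dimensional laws of their sum converge to those of $\theta_0Z$. Hence $Z_n\to Z_\theta$ in distribution in $C(\TT)$.

Replacing $A_R$ by a fresh uniform point in the definition of $Z_n$ gives a process independent of $A_R$. It changes $Z_n$ by at most $p_R/\sigma_n$, which has mean $\sigma_n\le\sqrt{p_1}\to0$. Therefore $(Z_n,A_R)$ converges in distribution to $(Z_\theta,A_0)$, where $A_0$ is uniform and independent of $Z_\theta$.

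\smallskip
\emph{Back to the line.} Let $c_n=\sqrt{2/\sigma_n}$ and let $\nu_n$ be the measure with density $c_ng(c_nx)$. It is the convolution of $\mu_n$ with a deterministic law tending to $\delta_0$, so it suffices to find the limit of $\nu_n$. Put $Y_n(u)=Z_n(\Theta+u)-Z_n(\Theta)$ and $U_n=G(0)=A_R-\Theta\bmod1$. By~\eqref{exact}, the quantile function of $\nu_n$ is
$$
Q_n(u)=\frac{G^{-1}(u)}{c_n}=\int_{U_n}^u\frac{ds}{2\sqrt{Y_n(s)}} .
$$
This is a function of $(Z_n,A_R)$ alone, since $\Theta$ is the minimum point of $Z_n$. By Skorokhod's theorem we may assume that $(Z_n,A_R)$ converges almost surely. As $Z_\theta$ has a single minimum point $s_*$, we get $\Theta\to s_*$. Hence $Y_n\to Y$ uniformly and $U_n\to U:=A_0-s_*\bmod1$. The variable $U$ is uniform and independent of $Z_\theta$. Since $Y>0$ on $(0,1)$, it follows that $Q_n(u)\to Q(u)$ for all $u\in(0,1)$. Thus $\nu_n\to\mu_\theta$.

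Finally, $Q$ is a $C^1$ diffeomorphism onto an open interval, and $1/Q'=2\sqrt Y$ tends to $0$ at both ends of $(0,1)$. This gives the statement on the density. \qed

\subsection{Proof of Theorem~\ref{thm-law}}
Take $p_v=1/n$, so that $\sigma_n=n^{-1/2}$ and $Z_\theta=Z$. The tree is a Galton--Watson tree with Poisson$(1)$ offspring conditioned on its size, and the increments are i.i.d., centred, with variance $2$ and exponential moments. For this model, the empirical measure $\mu_n$ of the points $x_v/(\sqrt2\,n^{1/4})$ converges in distribution to the ISE~\cite{Al,JM}. Theorem~\ref{thm-p} identifies the limit and gives the first formula of~\eqref{fY}. Differentiating it gives the second. Since $Z$ is $C^1$ and minimal at $s_*$, we have $Y'(0)=Y'(1)=0$. So $f'$ tends to $0$ at both ends of the support, and $f$ is $C^1$ on $\rs$. \qed

\subsection{Proof of Proposition~\ref{prop-funct}}
By~\eqref{fY}, $f'\circ Q$ is a cyclic shift of $2Z'$, and $f'(0)=2Z'(s_*+U)$. The point $s_*+U$ is uniform on $\TT$ and independent of $Z$, and $Z'(s)$ has variance $1/12$ for each $s$. This gives~(i).

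By Vervaat's theorem~\cite{Ve}, $B-\min B$ is a cyclic shift of a Brownian excursion $\mathbf e$. So $Z'$ is a cyclic shift of $\mathbf e-\int_0^1\mathbf e$, which gives~(ii).

By~\eqref{fourier}, $\int ff'^2=4\int_0^1Z'^2=\sum_k(N_k^2+N_k'^2)/(\pi k)^2$. Its Laplace transform is $\prod_k(1+2\lambda/(\pi k)^2)^{-1}$, which gives~(iii).

Lastly, $(\max f)^2/4=\max_{s,t}(Z(s)-Z(t))$. For $d=|s-t|\le1$, the variance of $Z(s)-Z(t)$ is $d^2(1-d)^2/12$, whose maximum is $1/192$. The maximum $M$ of a bounded centred Gaussian process with largest variance $v$ satisfies $\log\PP(M>y)\sim-y^2/(2v)$ as $y\to\infty$~\cite{MS}. Taking $y=x^2/4$ gives~(iv). \qed

\section{The ISE as a diffusion}\label{sec-sde}
The formulas of this section involve the map-Airy density~\cite{BFSS}
$$
\A(x)=2e^{-2x^3/3}\big(x\Ai(x^2)-\Ai'(x^2)\big).
$$
This is the positive, bounded density of the stable law with Laplace transform $\int e^{sx}\A(x)dx=\exp(s^{3/2}/3)$, $s\ge0$. The equation and the asymptotics of the Airy function give
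\begin{equation}\label{airy}
\A''+4x^2\A'+10x\A=0,\qquad\A(x)\sim\frac2{\sqrt\pi}\,x^{1/2}e^{-4x^3/3}\quad(x\to+\infty).
\end{equation}
Again we first state a consequence of the computation.

\begin{Propo}[{\bf The density at a given quantile}]\label{prop-quant}
For $0<u<1$, the pair $(Y(u),Y'(u))=\big(f(Q(u))^2/4,\,f'(Q(u))/2\big)$ has density
\begin{equation}\label{onept}
\frac{3\,(6y)^{1/3}}{\sqrt{2\pi}\,(u(1-u))^{5/2}}\;\A\!\left(\frac{3y/u-v}{(6y)^{1/3}}\right)\A\!\left(\frac{3y/(1-u)+v}{(6y)^{1/3}}\right),\qquad y>0,\ v\in\rs .
\end{equation}
For real $k>-10/3$,
\begin{equation}\label{moments}
\EE\,f(Q(u))^k=\frac4{3\sqrt\pi}\left(\frac{2^{7/4}}3\right)^k\frac{\Gamma(5/2+3k/4)}{\Gamma(2+k/2)}\,\big(u(1-u)\big)^{3k/4}.
\end{equation}
\end{Propo}

\begin{Theorem}[{\bf The Chapuy--Marckert equation}]\label{thm-sde}
Let $[x_-,x_+]$ be the support of the ISE, let $\ell(x)=f(x_-+x)$, and let $r(x)=1-\int_0^x\ell$. On a possibly enlarged probability space there is a Brownian motion $\beta$ such that, for $0<x<x_+-x_-$,
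\begin{equation}\label{sde}
d\ell'(x)=2\sqrt{\ell(x)}\,d\beta(x)+D\big(\ell(x),\ell'(x),r(x)\big)\,dx,
\end{equation}
where
$$
D(\ell,\ell',r)=\frac{4\ell'^2}{3\ell}+\left(\frac{16\,\ell}3\right)^{1/3}\frac{\A'}{\A}\!\left(\frac{\ell'+3\ell^2/(2r)}{(12\,\ell^2)^{1/3}}\right).
$$
\end{Theorem}

\noindent{\bf Comments}\\
{\bf 1.} Equation~\eqref{sde} is meant in integrated form on compact subintervals of $(0,x_+-x_-)$. The drift is real-analytic on the state space $\{\ell>0,\ r>0\}$, and is unbounded near $\ell=0$. The dilation by $2^{1/4}$ turns the coefficient $2\sqrt\ell$ into the coefficient $\sqrt{2\ell}$ that appears in~\cite{CM}.\\
{\bf 2.} Integrating~\eqref{moments} over $u$ gives $\EE f(0)^k=2^{k/4}3^{-k}\,\Gamma(1+3k/4)/\Gamma(1+k/2)$ for $k>-4/3$, which is the law of $f(0)$ found in~\cite{BM,BMJ}. For $k=-1$ the same integral is the mean width of the support. Its value $3\cdot2^{-1/4}\Gamma(1/4)/\sqrt\pi$ agrees with the mean of the largest label computed in~\cite{BM}.

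\subsection{The Kolmogorov diffusion near the origin}
Let $K_t=(I_t,V_t)$, where $V$ is a standard Brownian motion and $dI_t=V_t\,dt$. We write $\PP_z$ for its law when started from $z$. Its transition density is
$$
k_t\big((y,v),(y',v')\big)=\frac{\sqrt3}{\pi t^2}\exp\left(-\frac{6\big(y'-y-t(v+v')/2\big)^2}{t^3}-\frac{(v'-v)^2}{2t}\right),
$$
and we put $k_t=0$ for $t\le0$. For $z=(y,v)$ write $\bar z=(y,-v)$. Then $k_t(z,z')=k_t(\bar z',\bar z)$. Let $\HH=\{y>0\}$, let $\tau=\inf\{t>0:I_t=0\}$, which is a.s.\ finite, and let $k_t^+$ be the transition density of $K$ killed at $\tau$.

McKean~\cite{McK} proved that under $\PP_{(0,b)}$, with $b>0$, the pair $(\tau,-V_\tau)$ has density
\begin{equation}\label{mckean}
\Pi_b(t,w)=\frac{\sqrt3\,w}{\pi t^2}\,e^{-2(b^2-bw+w^2)/t}\operatorname{erf}\!\big(\sqrt{6bw/t}\big),\qquad t,w>0 .
\end{equation}
Put $\kappa=6\sqrt2\,\pi^{-3/2}$ and $\varphi(t,w)=w^{3/2}t^{-5/2}e^{-2w^2/t}$. Since $\operatorname{erf}x\le2x/\sqrt\pi$, with equivalence at $0$,
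\begin{equation}\label{dom}
b^{-1/2}\Pi_b(t,w)\le\kappa\,w^{3/2}t^{-5/2}e^{-w^2/t},\qquad\lim_{b\to0}b^{-1/2}\Pi_b(t,w)=\kappa\,\varphi(t,w).
\end{equation}
For $t>0$ and $(y,v)\in\HH$, define
\begin{equation}\label{defq}
q_t(y,v)=\frac{\sqrt\pi}2\,t^{-5/2}(6y)^{1/6}e^{-2v^3/(9y)}\,\A\!\left(\frac{3y/t-v}{(6y)^{1/3}}\right).
\end{equation}
A limit of the following kind, expressed as an integral, appears in~\cite{GJW}; see also~\cite{BDW}. We need its closed form.

\begin{Lemma}[{\bf Entrance from the origin}]\label{lem-q}
The function $q$ solves $\partial_tq=\frac12\partial_v^2q-v\,\partial_yq$. As $b\downarrow0$,
$$
b^{-1/2}\,k_t^+((0,b),z)\to\kappa\,q_t(z)
$$
uniformly for $(t,z)$ in compact subsets of $(0,\infty)\times\HH$.
\end{Lemma}

\begin{proof}
\emph{Properties of $q$.} Write $q=E\,\A(\zeta)$, with $\rho=(6y)^{1/3}$ and $\zeta=(3y/t-v)/\rho$. We have
\begin{gather*}
\partial_t\log E=-\frac5{2t},\qquad\partial_v\log E=-\frac{2v^2}{3y},\qquad\partial_y\log E=\frac1{6y}+\frac{2v^3}{9y^2},\\
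\partial_t\zeta=-\frac{3y}{t^2\rho},\qquad\partial_v\zeta=-\frac1\rho,\qquad\partial_y\zeta=\frac3{t\rho}-\frac\zeta{3y}.
\end{gather*}
Substituting, and using~\eqref{airy},
$$
\big(\tfrac12\partial_v^2-v\partial_y-\partial_t\big)q=\frac E{2\rho^2}\big(\A''(\zeta)+4\zeta^2\A'(\zeta)+10\zeta\A(\zeta)\big)=0 .
$$
Next, observe that
$$
-\frac{2v^3}{9y}-\frac43\zeta^3=-\frac{2v^2}t+\frac{6yv}{t^2}-\frac{6y^2}{t^3},
$$
which is a negative definite form in $(y,v)$. We use this identity and~\eqref{airy} when $\zeta\ge0$. When $\zeta<0$ we use the boundedness of $\A$ and the inequality $2v^3/(9y)\ge2v^2/(3t)$. Together with scaling, this gives
\begin{equation}\label{qbound}
q_1(z)\le Ce^{-c|z|^2},\qquad q_t(y,v)=t^{-9/4}q_1(t^{-3/2}y,t^{-1/2}v),
\end{equation}
and, for $w>0$, the boundary values
\begin{equation}\label{qbdry}
q_t(0+,w)=0,\qquad w\,q_t(0+,-w)=\varphi(t,w).
\end{equation}

\emph{Existence of the limit.} By the strong Markov property at $\tau$, and since $\Pi_b$ has mass $1$,
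$$
k_t^+((0,b),z)=\iint\Pi_b(s,w)\big[k_t((0,b),z)-k_{t-s}((0,-w),z)\big]\,ds\,dw .
$$
Let $(t,z)$ range over a compact subset of $(0,\infty)\times\HH$. The function $(s,w)\mapsto k_{t-s}((0,-w),z)$ is then uniformly bounded and Lipschitz on $[0,\infty)\times\rs$. Indeed, for small $t-s>0$ its exponent is at most $-c(1+w^2)/(t-s)$. Replacing $k_t((0,b),z)$ by $k_t(0,z)$ thus costs $O(b)$, and the new bracket is $O(\min(1,s+w))$. The product of this bound with the majorant in~\eqref{dom} is integrable. By dominated convergence, $b^{-1/2}k_t^+((0,b),z)$ converges locally uniformly to $\kappa\tilde q_t(z)$, where
$$
\tilde q_t(z)=\iint\varphi(s,w)\big[k_t(0,z)-k_{t-s}((0,-w),z)\big]\,ds\,dw .
$$

\emph{Identification.} Let $\psi(s,z)$, $0\le s\le t$, be a smooth solution of $(\partial_s+\frac12\partial_v^2+v\partial_y)\psi=0$, bounded and with bounded first derivatives. Integration by parts gives, for $0<\delta<t$,
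\begin{equation}\label{green}
\int_\HH q_t\,\psi(t,\cdot)=\int_\HH q_\delta\,\psi(\delta,\cdot)-\int_\delta^t\!\int_0^\infty\varphi(s,w)\,\psi(s,(0,-w))\,dw\,ds .
\end{equation}
To justify this, integrate over $\{y>\eps\}$ with a smooth cutoff at infinity, move all derivatives off $q$, and pass to the limit using~\eqref{qbound} and~\eqref{qbdry}.

Take first $\psi=1$ and let $t\to\infty$. As $\int_\HH q_t=Ct^{-1/4}$, we get $\int_\HH q_\delta=\int_\delta^\infty\!\int_0^\infty\varphi\,dw\,ds$. Take next $\psi(s,z)=\EE_z\chi(K_{t-s})$ with $\chi\in C_c^\infty(\HH)$, and set $\psi=0$ for $s>t$. By~\eqref{qbound}, $\int_\HH q_\delta\,|\psi(\delta,\cdot)-\psi(0,0)|=O(\delta^{1/4})$. Hence~\eqref{green} becomes
$$
\int_\HH q_t\chi=\int_\delta^\infty\!\int_0^\infty\varphi(s,w)\big[\psi(0,0)-\psi(s,(0,-w))\big]\,dw\,ds+O(\delta^{1/4}).
$$
As $\delta\to0$ the right-hand side tends to $\int_\HH\tilde q_t\chi$. Both $q_t$ and $\tilde q_t$ are continuous, so they are equal.
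\end{proof}

\subsection{The transitions of $(Y,Y')$}
\begin{Lemma}[{\bf $Y$ is an excursion of the Kolmogorov diffusion}]\label{lem-exc}
Let $0<u\le u'<1$ and $d=u'-u$. For every non-negative measurable functional $\Psi$,
\begin{equation}\label{fdd}
\EE\,\Psi\big((Y,Y')(u+s),\,0\le s\le d\big)=\kappa\int_\HH q_u(z)\;\EE_z\Big[\Psi(K_s,\,0\le s\le d)\,\one_{\tau>d}\;q_{1-u'}(\bar K_d)\Big]dz .
\end{equation}
\end{Lemma}

\begin{proof}
Both sides are measures on paths that stay in $\HH$. We may therefore assume that $\Psi$ is bounded and continuous, and vanishes unless the path stays in some fixed compact subset of $\HH$. If $e$ is a path of finite duration, $\Psi[e]$ denotes the value of $\Psi$ on the part of $e$ between times $u$ and $u'$. It is $0$ if the duration is at most $u'$.

\emph{Raising the floor.} For $s\in\TT$ with $Z'(s)>0$, let $\tau_s$ be the least $t>0$ such that $Z(s+t)=Z(s)$, and let $e_s=(Z(s+t)-Z(s),Z'(s+t))_{0\le t\le\tau_s}$. For $\eps>0$ put
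$$
\omega_\eps(s)=\eps^{-1}\max(Z'(s),0)\;\one\{\tau_s>1/2,\ Z(s)<\min Z+\eps\}.
$$
For $h>0$, at most one excursion of $Z$ above the level $\min Z+h$ lasts more than $1/2$. Call it $e^h$, in the same parametrization as $e_s$. Let $\Xi$ be a bounded functional, set to $0$ when there is no such excursion. By stationarity, and then by the area formula and Sard's lemma for the $C^1$ function $Z$,
$$
\EE\big[\omega_\eps(0)\,\Xi(e_0)\big]=\EE\int_\TT\omega_\eps(s)\,\Xi(e_s)\,ds=\EE\,\frac1\eps\int_0^\eps\Xi(e^h)\,dh .
$$
Since $s_*$ is the only minimum point, $e^h$ exists for small $h$ and converges to $(Y,Y')$ as $h\to0$. Its duration tends to $1$, and its initial and final velocities tend to $0$. Two facts follow. First, $\EE[\omega_\eps(0)\Psi[e_0]]$ tends to the left-hand side of~\eqref{fdd}. Second, the law $\pi_\eps$ of $(b,t,w)=(Z'(0),\tau_0,-Z'(\tau_0))$ under the weighted measure $\omega_\eps(0)\,d\PP$ converges to the unit mass at $(0,1,0)$.

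\emph{Conditioning on $(b,t,w)$.} The event $Z'(0)=b$ is the event $\int_0^1B=-b$. Given this event, $(Z-Z(0),Z')$ is therefore the bridge of $K$ from $(0,b)$ to $(0,b)$ in time $1$. If $b>0$, then $\tau_0<1$, and $\omega_\eps(0)$ depends only on $b$, on $\tau_0$ and on the path after $\tau_0$. By the strong Markov property of the bridge,
\begin{equation}\label{mix}
\EE\big[\omega_\eps(0)\Psi[e_0]\big]=\int\EE_{(0,b)}\big[\Psi[(K_s)_{s\le\tau}]\ \big|\ \tau=t,\ V_\tau=-w\big]\,\pi_\eps(db,dt,dw).
\end{equation}

We now compute the integrand. For almost every $z\in\HH$, the density of $(\tau,-V_\tau)$ under $\PP_z$ is
$$
(s,w)\longmapsto w\,k_s^+((0,w),\bar z).
$$
Indeed, integrate over the starting height and apply the area formula to the running minimum of $I$. This shows that the density is $w\,k_s(z,(0,-w))$ times the probability that the bridge from $z$ to $(0,-w)$ stays in $\HH$ before time $s$. Reversing time gives the stated expression. By the Markov property at times $u$ and $u'$, the integrand of~\eqref{mix} thus equals, for $t>u'$ and $\pi_\eps$-almost everywhere,
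$$
\frac w{\Pi_b(t,w)}\int_\HH k_u^+((0,b),z)\;\EE_z\Big[\Psi(K_s,\,0\le s\le d)\,\one_{\tau>d}\;k^+_{t-u'}\big((0,w),\bar K_d\big)\Big]dz .
$$
Let $(b,t,w)\to(0,1,0)$. By~\eqref{mckean}, $\Pi_b(t,w)/w\sim\kappa\sqrt{bw}$. By Lemma~\ref{lem-q} and the support condition on $\Psi$, the last display tends to the right-hand side of~\eqref{fdd}. The integrand of~\eqref{mix} is bounded by $\sup|\Psi|$, so we may let $\eps\to0$ in~\eqref{mix} to conclude.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-quant}}
By Lemma~\ref{lem-exc} with $u'=u$, the density of $(Y(u),Y'(u))$ is $\kappa\,q_u(z)\,q_{1-u}(\bar z)$. The exponential factors in~\eqref{defq} cancel, and we obtain~\eqref{onept}. Integrate over $v$, using the stability relation $(\A*\A)(x)=2^{-2/3}\A(2^{-2/3}x)$. One finds that
$$
X=\frac{(6Y(u))^{2/3}}{2^{5/3}\,u(1-u)}
$$
has density $6\pi^{-1/2}x^{3/2}\A(x)$ on $(0,\infty)$. Now $f(Q(u))=2^{7/4}3^{-1/2}(u(1-u)X)^{3/4}$. So~\eqref{moments} follows from the classical Mellin transform of a stable density~\cite{Zo},
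$$
\int_0^\infty x^s\A(x)\,dx=\frac23\,3^{-2s/3}\,\frac{\Gamma(1+s)}{\Gamma(1+2s/3)},\qquad s>-1 .\eqno\qed
$$

\subsection{Proof of Theorem~\ref{thm-sde}}
Put $h(u,z)=q_{1-u}(\bar z)$. This function is smooth and positive on $(0,1)\times\HH$, and $(\partial_u+\frac12\partial_v^2+v\partial_y)h=0$ by Lemma~\ref{lem-q}. Lemma~\ref{lem-exc} says that on each interval $[u,1)$ the process $(Y,Y')$ is the Doob transform by $h$ of the killed diffusion $K$. Apply It\^o's formula and Girsanov's theorem up to the exit times of compact subsets of $\HH$, which $(Y,Y')$ does not exhaust before time $1$. We obtain a Brownian motion $\tilde\beta$ in the filtration of $(Y,Y')$ such that, on $(0,1)$,
\begin{equation}\label{masssde}
dY'(u)=d\tilde\beta(u)+(\partial_v\log h)\big(u,Y(u),Y'(u)\big)\,du .
\end{equation}
By~\eqref{defq},
$$
\partial_v\log h(u,y,v)=\frac{2v^2}{3y}+\frac1{(6y)^{1/3}}\,\frac{\A'}\A\!\left(\frac{3y/(1-u)+v}{(6y)^{1/3}}\right).
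$$

The support of the ISE is compact, so $\int_0^1du/\sqrt{Y(u)}<\infty$. By Theorem~\ref{thm-law}, the function $u(x)=1-r(x)$ is the inverse of $u\mapsto\int_0^uds/(2\sqrt{Y(s)})$. In particular each $u(x)$ is a stopping time, and
$$
du(x)=\ell(x)\,dx,\qquad Y(u(x))=\ell(x)^2/4,\qquad Y'(u(x))=\ell'(x)/2 .
$$
The continuous local martingale $\beta(x)=\int_0^{u(x)}(2\sqrt{Y})^{-1/2}\,d\tilde\beta$ has bracket $x$ up to $x_+-x_-$. It therefore extends to a Brownian motion on an enlarged space, and $d\tilde\beta(u(x))=\sqrt{\ell(x)}\,d\beta(x)$. Changing time in~\eqref{masssde} gives~\eqref{sde} with $D=2\ell\,(\partial_v\log h)(1-r,\ell^2/4,\ell'/2)$. This is the announced expression. \qed

\section{General trees and universality}\label{sec-univ}
Consider a branching random walk on $\zs$ started from $0$. Independently for each node, the number of children and their displacements are distributed as $(\xi;\eta_1,\dots,\eta_\xi)$, whose joint law is arbitrary subject to the following conditions:
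\begin{equation}\label{hyp}
\EE\xi=1,\qquad0<\sigma_\xi^2:=\operatorname{Var}\xi<\infty,\qquad\EE\sum_{i\le\xi}\eta_i=0,\qquad0<\sigma_\eta^2:=\EE\sum_{i\le\xi}\eta_i^2<\infty .
\end{equation}
We also assume aperiodicity: the possible values of $\xi$ generate the group $\zs$, and so do the possible displacements. Let $X_n$ be the vertical profile of the tree conditioned to have $n$ nodes, extended to $\rs$ by linear interpolation. Put $\gamma=\sigma_\xi^{1/2}/\sigma_\eta$ and
$$
f_n(x)=\gamma^{-1}n^{-3/4}X_n(\gamma^{-1}n^{1/4}x).
$$

\begin{Theorem}[{\bf A universal local limit law}]\label{thm-univ}
For every $s<3/2$, the function $f_n$ converges in distribution, in the Sobolev space $H^s(\rs)$, to the function $f$ constructed in Theorem~\ref{thm-law}. In particular, $(f_n,f_n')$ converges in distribution to $(f,f')$ in $C_0(\rs)\times L^2(\rs)$.
\end{Theorem}

\noindent{\bf Comments}\\
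{\bf 1.} The three families of~\cite{BM} are covered, with $\gamma=2^{1/4}$, $2^{-1/4}3^{1/2}$ and $2^{-1/4}$. For each of them, Theorems~\ref{thm-law} and~\ref{thm-univ} give the joint limit of $n^{-3/4}X_n(\lfloor\lambda n^{1/4}\rfloor)$, for all $\lambda$ at once, as an explicit function of one Brownian bridge and one uniform variable.\\
{\bf 2.} The reduction to a Fourier estimate comes from~\cite{BMJ}, and its proof by generating functions from~\cite{DJ}. The new point is the control of the mixed term in~\eqref{split} below. We do not prove uniform convergence of $f_n'$, which is known for binary trees~\cite{CM}.

\subsection{Proof of Theorem~\ref{thm-univ}}
We use two known results. First, under~\eqref{hyp}, the labels of $k$ independent uniform nodes, multiplied by $\gamma n^{-1/4}$, converge jointly in law to $k$ independent samples from the ISE~\cite{ADGM}. Consequently the measure $f_n(x)dx$ converges in distribution to the ISE. Second, let $\mathcal T$ be the unconditioned tree and $T(z)=\EE z^{|\mathcal T|}$. By~\cite[Lemma~A.2]{Ja}, $T$ is analytic with $|T|<1$ in a domain
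$$
\Delta=\{z:|z|<1+\delta,\ z\ne1,\ |\arg(z-1)|>\alpha\},\qquad\delta>0,\quad0<\alpha<\pi/2,
$$
and $1-T(z)\sim\sqrt2\,\sigma_\xi^{-1}\sqrt{1-z}$ as $z\to1$ in $\Delta$. Moreover $\PP(|\mathcal T|=n)\sim cn^{-3/2}$.

\smallskip
\emph{Generating functions.} Let $\Sigma(t)$ be the sum of $e^{itj}$ over the labels $j$ of the nodes of $\mathcal T$, and put
$$
S_1(t)=\EE\big[z^{|\mathcal T|}\Sigma(t)\big],\qquad S_2(t)=\EE\big[z^{|\mathcal T|}|\Sigma(t)|^2\big].
$$
Define a probability $\PP^*$ by $\EE^*\psi(\xi,\eta)=\EE\sum_{i\le\xi}\psi(\xi,\eta_i)$, and let
$$
a(z,t)=z\,\EE^*\big[T^{\xi-1}e^{it\eta}\big],\qquad b(z,t)=z\,\EE\Big[T^{\xi-2}\sum_{i\ne j}e^{it(\eta_i-\eta_j)}\Big].
$$
Both functions are analytic in $z$ and bounded on $\Delta$, uniformly in $t$. Decomposing the tree at its root gives, for $|z|<1$,
\begin{equation}\label{S12}
S_1(t)=\frac T{1-a(z,t)},\qquad S_2(t)=\frac{S_1(t)+S_1(-t)-T+b(z,t)S_1(t)S_1(-t)}{1-a(z,0)} .
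\end{equation}

\emph{The denominators.} We claim that, after shrinking $\Delta$,
\begin{equation}\label{denom}
|1-a(z,t)|\ge c\big(|1-z|^{1/2}+t^2\big),\qquad z\in\Delta,\ |t|\le\pi .
\end{equation}
Write
\begin{equation}\label{split}
1-a(z,t)/z=\EE^*\big[1-T^{\xi-1}\big]+\EE^*\big[1-e^{it\eta}\big]-\EE^*\big[(1-T^{\xi-1})(1-e^{it\eta})\big].
\end{equation}
Let $(z,t)\to(1,0)$. Since $\EE^*(\xi-1)=\sigma_\xi^2$, the first term is equivalent to $\sigma_\xi^2(1-T)$. The second is equivalent to $\sigma_\eta^2t^2/2$. By dominated convergence,
$$
\EE^*\big|1-T^{\xi-1}\big|^2\le\EE^*\min\big(4,\xi^2|1-T|^2\big)=o(|1-T|).
$$
So the third term is $o(|t|\,|1-T|^{1/2})$ by the Cauchy--Schwarz inequality. Therefore
$$
1-a(z,t)=\sqrt2\,\sigma_\xi\sqrt{1-z}+\sigma_\eta^2t^2/2+o\big(|1-z|^{1/2}+t^2\big).
$$
As $\operatorname{Re}\sqrt{1-z}\ge c|1-z|^{1/2}$ in $\Delta$, this proves~\eqref{denom} near $(1,0)$. If $|z|\le1$ and $z\ne1$, then $|a(z,t)|\le\EE^*|T|^{\xi-1}<1$. If $z=1$ and $0<|t|\le\pi$, then $a(1,t)=\EE^*e^{it\eta}\ne1$ by aperiodicity. The claim follows by continuity and compactness.

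\smallskip
\emph{Conclusion.} By~\eqref{S12} and~\eqref{denom}, $S_2(t)$ extends analytically to $\Delta$, where it is bounded by $C|1-z|^{-1/2}t^{-4}$ for $0<|t|\le\pi$. The transfer theorem of~\cite{FO} bounds its $n$th coefficient by $Cn^{-1/2}t^{-4}$, uniformly in $t$. Hence
$$
\EE\big[\,|\Sigma(t)/n|^2\ \big|\ |\mathcal T|=n\big]\le\frac C{nt^4},\qquad0<|t|\le\pi .
$$
The Fourier transform of $f_n$ at $y$ is $n^{-1}\Sigma(t)\big(\sin(t/2)/(t/2)\big)^2$, with $t=\gamma n^{-1/4}y$. Since $\Sigma(t)$ and $\sin^2(t/2)$ are $2\pi$-periodic, it follows that
$$
\EE|\hat f_n(y)|^2\le C\min(1,y^{-4})\qquad\text{for all }y\in\rs .
$$
The same bound holds for $f$, by weak convergence. Let $P_L$ be the projection on the frequencies $|y|\le L$. It is continuous from the space of probability measures to $H^s$, so $P_Lf_n\to P_Lf$ in distribution. Finally, $\EE\|f_n-P_Lf_n\|_{H^s}^2\le CL^{2s-3}$ for $L\ge1$, uniformly in $n$, and likewise for $f$. Letting $L\to\infty$ proves the convergence in $H^s$. The last statement of the theorem is the case $s=1$. \qed

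\end{document}
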